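\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\re}{\operatorname{Re}}

\title{Central values of L-functions over CM fields in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit formula for the central $L$-value of a tempered conjugate-symplectic automorphic representation of $GL_{2n}$ over a CM field. The value is expressed by one Bessel coefficient of a newform on a unitary group, and every local constant is computed in closed form. The integer $n$, the conductor and the weights are arbitrary. The case $n=1$ contains the Rankin $L$-functions of Hilbert newforms considered by Hui Xue.
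\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We extend to $GL_{2n}$ the explicit central value formula that Hui Xue \cite{X} obtained for $GL_2$. Let $F$ be a totally real field and let $K$ be a totally imaginary quadratic extension of $F$. Let $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_k$ be an automorphic representation of $GL_{2n}(\BA_K)$, where the $\Pi_i$ are distinct, cuspidal and conjugate-symplectic.

The basic example is $\Pi=\pi_{0,K}\otimes\chi$. Here $\chi$ is a character of $\BA_K^\times/K^\times\BA_F^\times$, and $\pi_0$ is a cuspidal representation of $GL_{2n}(\BA_F)$ of symplectic type, whose base change $\pi_{0,K}$ we take to be cuspidal if $n>1$. Then $L(s,\Pi)$ is the Rankin $L$-function $L(s,\pi_0\times\pi_\chi)$. When $n=1$ and $\pi_0$ comes from a Hilbert newform, this is the $L$-function of \cite{X}.

A hermitian space takes the place of the quaternion algebra. Put $r=n-1$. For $\lambda\in F^\times$ let $V$ be the orthogonal sum of $r$ hyperbolic planes $Kx_i+Kx_i^*$, with $\langle x_i,x_i^*\rangle=1$, and of two lines $Kw$ and $Ke$, with $\langle w,w\rangle=1$ and $\langle e,e\rangle=\lambda$. Let $G=U(V)$ and $U_1=U(Kw)$. Let $N$ be the unipotent radical of the stabilizer of the flag spanned by $x_1,\dots,x_r$. The Bessel period of a cusp form $\varphi$ on $G$ is
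$$P(\varphi)=\int_{[U_1N]}\varphi(u)\psi_N(u)^{-1}du,\qquad
\psi_N(u)=\psi_K\Big(\sum_{i<r}\langle ux_{i+1},x_i^*\rangle+\langle ue,x_r^*\rangle\Big).$$
For $n=1$ the group $N$ is trivial and $P$ is a toric period.

\medskip
{\bf Assumption.} $\pi$ is a cuspidal representation of $G(\BA_F)$ with base change $\Pi$. Each $\pi_v$ is tempered and has a nonzero $(U_1N,\psi_N)$-equivariant functional.
\medskip

For a tempered $\Pi$ this is a condition on signs, like the condition that selects the quaternion algebra in \cite{X}. If some $\epsilon(1/2,\Pi_i)$ is $-1$, the central value is zero. Otherwise $\lambda$ and $\pi$ exist, by the local Gan--Gross--Prasad conjecture \cite{GGP,BP1,HX} and the multiplicity formula \cite{Mo,KMSW}. Temperedness is known for Hilbert newforms, and more generally for regular algebraic $\pi_0$.

Let $S$ consist of the infinite places, the places ramified in $K$, and the places where $\Pi$ is ramified. Here is our result in brief. The constant is written out in Theorem \ref{main}, in Section \ref{s4}.

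\begin{thm}
The representation $\pi$ contains a distinguished line of newforms. For $\varphi\neq0$ on this line,
$$L^S(1/2,\Pi)=C\cdot\frac{L^S(1,\pi,\Ad)}{(\varphi,\varphi)}\cdot|\widehat\varphi(1)|^2 .$$
Here $\widehat\varphi(1)$ is the first Bessel coefficient of $\varphi$, which equals $P(\varphi)$ if $n=1$, and $C$ is an explicit positive constant.
\end{thm}

For $n=1$, explicit forms of Waldspurger's formula \cite{Wa} were proved by Gross \cite{Gr}, Zhang \cite{Z} and Popa \cite{Po}. The theorem of \cite{X} allows general weights, but needs $2$, the level and the discriminant of $K/F$ to be coprime. Such hypotheses were weakened in \cite{MW,FMP} and removed by Cai, Shu and Tian \cite{CST}. So our theorem is new for $n\ge2$, where it likewise needs no hypothesis on ramification or weights.

In higher rank the analogue of Waldspurger's formula was conjectured by Liu \cite{Li}. It was proved by Furusawa and Morimoto \cite{FM} under local conditions and by Beuzart-Plessis and Chaudouard \cite{BPC} in general. It is our global input. It leaves a regularized integral at each place of $S$, and our task is to find test vectors and evaluate these integrals. For Siegel forms of degree two and squarefree level a similar task was carried out in \cite{DPSS}.

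The closest local result is due to Dang \cite{Da}; see also \cite{AOY,At}. At inert places of odd residue characteristic, with residue field not too small, she proves that newforms exist and computes a corank one relative character, using the Jacquet--Rallis fundamental lemma. Uniqueness in even dimension is left open there. Our argument gives uniqueness, and it also covers dyadic, ramified and archimedean places. At a finite place ramified in $K$ we characterize the newform by a Hecke algebra, and we do not obtain a description by a congruence subgroup.

The proof places $G$ between unitary groups in $2n-1$ and $2n+1$ variables. A doubling integral converts a Rankin--Selberg integral on the smaller group into one on the larger group. The latter is symmetric in all its variables, so the doubling functional equation spreads to each of them. The link between doubling and Bessel integrals goes back to Ginzburg, Piatetski-Shapiro and Rallis \cite{GPR}, and we use the local form of the pullback formula of Garrett, B\"ocherer and Shimura (see \cite{Sh}). Producing the newform from an ideal in a Hecke algebra is the idea of Jacquet, Piatetski-Shapiro and Shalika \cite{JPS}. Our archimedean definition is modelled on that of Humphries \cite{Hu} for $GL_n$.

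\subsection{Notations}
We write $\eta$ for the quadratic character of $K/F$, and $D_F$, $D_K$ for the absolute values of the discriminants. The character $\psi_K$ is the standard character of $\BA_\BQ/\BQ$ composed with the trace. Global measures are Tamagawa measures. An $L$-function is complete unless it has a superscript $S$, and $\Gamma_\BR(s)=\pi^{-s/2}\Gamma(s/2)$, $\Gamma_\BC(s)=2(2\pi)^{-s}\Gamma(s)$. We let $\fc(\Pi)$ be the conductor of $\Pi$ and put $\fc=\fc(\Pi)\cap F$.

Let $W=e^\perp$ and $H=U(W)$. The stabilizer in $H$ of $Kx_1+\dots+Kx_r$ has Levi factor $m(GL_r)\times U_1$ and unipotent radical $N_P$. We denote by $N_j$ the upper unipotent subgroup of $GL_j$ over $K$. The action on $x_1,\dots,x_r,e$ identifies $N/N_P$ with $N_n$. We put $N_H=N\cap H$.

In local discussions we drop $v$, and $|\cdot|$ is the module of $K$. At a finite place $\CO$ is the ring of integers of $K$, $\fd$ is the different of $K/F$, and $q$ is the order of the residue field of $F$. If moreover $K$ is a field, $\fp=(\varpi)$ is its prime. The dual of a lattice $L$ is $L^\vee=\{x:\langle x,L\rangle\subset\fd^{-1}\}$. We call $L$ \emph{even} if $\langle x,x\rangle$ is integral for all $x\in L$.

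The letter $\mu$ denotes an unramified character of $K^\times$, and $\mu^*(a)=\mu(\bar a)^{-1}$. If $K$ is a field we write $\mu=|\cdot|^s$, and $X=\mu(\varpi)$ at a finite place. If $K$ is split there are two such variables. For a tuple $\tau=(\mu_i)$ and $z\in\{0,1\}$ we put
$$A_z(\tau)=\prod_{i<j}L(z,\mu_i/\mu_j),\qquad
E_z(\tau)=\prod_iL(z,\mu_i)L(z,\eta\mu_i|_{F^\times})\prod_{i<j}L(z,\mu_i/\mu_j^*),$$
and $L(1/2,\Pi\times\tau)=\prod_iL(1/2,\Pi\times\mu_i)$.

\section{Preliminaries}

In this section we fix a place $v$. We recall what is needed about Bessel functionals and doubling integrals, and then describe the newforms.

\subsection{Bessel functionals}\label{s21}
We first rescale the basis. Replace $e$ by $\theta'e$, each $x_i$ by $\theta^{i-n}\theta'x_i$, and the $x_i^*$ by the dual vectors. At a real place we take $\theta=1$ and $\theta'=|\lambda|_\BR^{-1/2}$. At a finite place $\theta$ generates the different of $K/\BQ_p$, and $\theta'$ is chosen so that the new vector $e$ satisfies
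\begin{equation}\label{kappa}
\langle e,e\rangle^{-1}\CO=\fc(\Pi)\fp^\kappa,\qquad \kappa\in\{0,1\}.
\end{equation}
At split and real places we take $\kappa=0$. We will see that $\kappa=0$ at inert places too, so $\langle e,e\rangle^{-1}$ always generates $\fc$. In the new basis $\psi_N$ is given by the same formula, except that at a finite place $\psi_K$ is replaced by a character of conductor $\CO$.

At a finite place let $\CK\subset H$ be the stabilizer of
$$\Lambda=\bigoplus_i(\CO x_i\oplus\fd^{-1}x_i^*)\oplus\CO w .$$
It is a special maximal compact subgroup. Its root subgroups act trivially on $\Lambda^\vee/\Lambda$. Hence the kernel $\CK_0$ of this action satisfies $\CK\subset U_1\CK_0$. At a real place $\CK$ is the maximal compact subgroup that preserves the positive form with orthonormal basis $x_i,x_i^*,w$.

We use the self-dual measure on $K$ and on the entries of $N_j$, and we put $d^\times t=\zeta_K(1)dt/|t|$. The maximal compact subgroup of $U_1$ and the group $\CK$ have volume $1$. At a finite place $N_P\cap\CK$ has volume $1$. At a real place $N_P$ has coordinates $\langle ux_j^*,w\rangle$ and $\langle ux_j^*,x_i^*\rangle$ for $i<j$, which carry the self-dual measure, and $\operatorname{Im}\langle ux_j^*,x_j^*\rangle$, which carry Lebesgue measure. This fixes measures on $N$ and $N_H$, and on $H$ by the Iwasawa decomposition.

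For $\tau=(\mu_1,\dots,\mu_r)$ let $I(\tau)$ be the principal series of $H$ induced from $\tau$ and the trivial character of $U_1$. Let $f_\tau$ be its $\CK$-fixed vector with $f_\tau(1)=1$, and let $\Omega_\tau$ be its spherical function. With our measures the Gindikin--Karpelevich function is $c(\tau)=A_0E_0/(A_1E_1)$ at every place. Let $w_0\in m(GL_r)$ be the antidiagonal permutation and put
$$W_\tau(h)=A_1(\tau)\int_{N_r}f_\tau(w_0m(u)h)\,\psi_N(m(u))\,du .$$
On $GL_r$ this is $|\det|^{n/2}$ times the normalized spherical Whittaker function. It is therefore entire and symmetric in $\tau$.

Let $\alpha(\phi,\phi')$ be the regularized integral of $(\pi(u)\phi,\phi')\psi_N(u)^{-1}$ over $U_1N$, as in \cite[\S8]{BPC}. By multiplicity one \cite{GGP,JSZ} and positivity,
$$\alpha(\phi,\phi')=B(\phi)\overline{B(\phi')}$$
for a Bessel functional $B$. Suppose that $K$ is a field. Then $B\ne0$ by the Assumption and \cite[\S7.2]{BP}. Let $t=\mathrm{diag}(t_1,\dots,t_r)$ and $g_0\in U(Kw+Ke)$. Put $y=\|g_0^{-1}e\|^{-1}$, where $\|\cdot\|$ is the largest module of a coordinate, and write $|t_n|=y$. For $k$ in a compact set and all $\varepsilon,R>0$,
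\begin{equation}\label{gauge}
|B(\pi(m(t)g_0k)\phi)|\ll\delta_N(t)^{1/2}y^{1/2}\|m(t)g_0\|^{\varepsilon}\prod_{i=1}^r\Big(1+\frac{|t_i|}{|t_{i+1}|}\Big)^{-R}.
\end{equation}
Here $\delta_N$ is the modulus character, and the implied constant is a continuous seminorm in $\phi$. This is the temperedness estimate of \cite[\S\S6.7, 7.3]{BP}. The last product comes, as usual, from the smoothness of $\phi$ under $N$.

We define
$$Z(\phi,\tau)=\int_{U_1N_H\backslash H}B(\pi(h)\phi)W_\tau(h)\,dh,\qquad
\Xi(\phi,\tau)=\frac{E_1(\tau)Z(\phi,\tau)}{L(1/2,\Pi\times\tau)} .$$
These depend only on the $\CK$-average of $\phi$. If $K$ is a field, \eqref{gauge} gives convergence for $\re\mu_i>-1/2$.

At every place, for $\CK$-fixed $\phi$ and unitary $\tau$, we have
\begin{equation}\label{relation}
\int_H(\pi(h)\phi,\phi)\,\Omega_\tau(h)\,dh=\zeta_K(1)^{-r}\,\big|Z(\phi,\tau)/A_1(\tau)\big|^2 .
\end{equation}
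This is the relation of \cite[\S8]{BPC} between corank one and Bessel local periods, written for the spherical vector of $I(\tau)$. The constant is read off from Fourier inversion along the columns of $N_n$, which gives
$$\int_{U_1N_P}(\pi(u)\phi,\phi')\,du=\int_{N_r\backslash GL_r}\alpha\big(\pi(m(a))\phi,\pi(m(a))\phi'\big)|\det a|^{-n}da .$$
Here $da=\prod da_{ij}/|\det a|^r$ is $\prod_{j\le r}\zeta_K(j)^{-1}$ times the Iwasawa measure. The spherical Plancherel density of $GL_r$ is $|A_1|^2\prod_{j\le r}\zeta_K(1)/\zeta_K(j)$ times the Whittaker one. Together these account for the factor $\zeta_K(1)^{-r}|A_1|^{-2}$.

\begin{lem}\label{norm}
Put $\Delta=\prod_{j=2}^{2n-1}L(j,\eta^j)$, and let $d\tau$ be the measure on unitary tuples dual to $d^\times t$. If $K$ is a field and $\phi$ is $\CK$-fixed, then
$$(\phi,\phi)=\frac1{\Delta\,2^rr!}\int\frac{|E_1(\tau)Z(\phi,\tau)|^2}{|A_0(\tau)E_0(\tau)|^2}\,d\tau .$$
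In particular $\Xi$ is injective on $\pi^\CK$.

If $K$ is split, let $Z_\omega$ be the integral $Z$ for $\pi\otimes\omega\circ\det$, where $\omega$ is a unitary unramified character of $U_1=F^\times$. Then the formula holds with $(2r+1)!$ for $2^rr!$, with $Z_\omega$ for $Z$, and with an additional average over $\omega$.
\end{lem}

\begin{proof}
The restriction to $H$ of a tempered matrix coefficient of $G$ is a Harish-Chandra Schwartz function. Its value at $1$ is the integral of its spherical transform against $c(\rho)|c(\tau)|^{-2}d\tau$, divided by the order of the Weyl group. Here $\rho=(|\cdot|^r,\dots,|\cdot|)$, and the product $c(\rho)$ telescopes to $\zeta_K(1)^r/\Delta$. Now insert \eqref{relation}. In the split case the spherical spectrum consists of the representations $I(\tau)\otimes\omega\circ\det$.
\end{proof}

\subsection{Doubling integrals}
Let $U$ be a hermitian space of dimension $M$. Put $U^\square=U\oplus U^-$, where $U^-$ carries the opposite form, and let $U^\triangle$ be the diagonal. The unitary group of $U$ acts on the first summand. A \emph{section} is a function on the unitary group of $U^\square$ such that
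$$\CF(pg)=(\mu|\cdot|^{M/2})(\det p|_{U^\triangle})\,\CF(g)$$
whenever $p$ preserves $U^\triangle$. We put $b_M(\mu)=\prod_{j=1}^ML(j,\eta^{M-j}\mu|_{F^\times})$.

At a finite place the even self-dual lattices $\CL\subset U^\square$ are maximal, so they form one orbit under the stabilizer of $U^\triangle$. Let $\CF_\CL$ be the section that is fixed by the stabilizer of $\CL$ and has $\CF_\CL(1)=1$. An even lattice $L\subset U$ gives an even self-dual lattice and a group,
$$L^\square=\{(x,x')\in L^\vee\times L^\vee:x-x'\in L\},\qquad\Gamma(L)=\{g:(g-1)L^\vee\subset L\}.$$
Intersecting $gL^\square$ with $U^\triangle$ shows that, for $g$ in the unitary group of $U$,
\begin{equation}\label{denom}
\CF_{L^\square}(g)=(\mu|\cdot|^{M/2})(\mathfrak n(g)).
\end{equation}
Here $\mathfrak n(g)$ is the $\CO$-index of $\{x\in L^\vee:g^{-1}x-x\in L\}$ in $L^\vee$. It is an integral ideal, and it is trivial exactly when $g\in\Gamma(L)$.

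At a real place fix a Cartan majorant on $U$ and use it on both summands of $U^\square$. Let $\CF_0$ be the section fixed by the resulting maximal compact subgroup, with $\CF_0(1)=2^{-Ms}$. If $g$ in the unitary group of $U$ has Cartan coordinates $\xi_i$, then
\begin{equation}\label{cosh}
\CF_0(g)=2^{-Ms}\prod_i(\cosh\xi_i)^{-2s-M}.
\end{equation}

\begin{lem}\label{sph}
Let $U=W$, and let $\CF$ be $\CF_{\Lambda^\square}$ or $\CF_0$. For $\re\mu$ large,
$$\int_H\CF(h)\Omega_\tau(h)\,dh=c\,\frac{L(1/2,\mu)\prod_iL(1/2,\mu\mu_i)L(1/2,\mu\mu_i^*)}{b_M(\mu)},$$
with $c>0$ independent of $\mu$ and $\tau$. The same holds for a sum of hyperbolic planes, without the factor $L(1/2,\mu)$.
\end{lem}

\begin{proof}
This is the standard computation, and we check that it applies to every $K/F$. Split off a hyperbolic plane and take the constant term of $\CF$ along the stabilizer of an isotropic line. By \cite[\S4]{LR} this is an intertwining operator. It carries $\CF$ to a multiple of the product of the spherical doubling sections for $K^\times$ and for the space of dimension $M-2$. By the Gindikin--Karpelevich formula the multiple is a constant times
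$$\frac{L(M-1,\mu|_F)}{L(M,\mu|_F)}\prod_{j=1}^{M-2}\frac{L(j,\mu/\mu^*)}{L(j+1,\mu/\mu^*)}
=L(1,\mu/\mu^*)\frac{b_{M-2}(\mu)}{b_M(\mu)} .$$
The integral over $K^\times$ is a constant times $L(1/2,\mu\mu_1)L(1/2,\mu\mu_1^*)/L(1,\mu/\mu^*)$.

We are reduced to $M\le1$, where only the ramified case needs comment. There half of $U_1$ is congruent to $1$ modulo $\fd$, and $\mathfrak n(g)=\fp$ on the other half. So the integral is $(1+q^{-s-1/2})/2$, as required.

At a real place this argument gives the formula up to an exponential in $s$. The exponential is trivial, since by \eqref{cosh} both sides are asymptotic to $2^{-Ms}$ times a multiple of a power of $s$.
\end{proof}

Now take $U=V$ and put
$$Q(\CF,\mu)\phi=\frac{b_{2n}(\mu)}{L(1/2,\Pi\times\mu)}\int_G\CF(g)\pi(g)\phi\,dg .$$
The integral converges for $\re\mu>-1/2$ because $\pi$ is tempered \cite[\S9]{GI}. For a lattice $\CL$ as above put $L'=\{x:(x,x)\in\CL\}$ and $\mathfrak f(\CL)=(\fd^{2n}\det L')^{-1}$, where $\det$ is the Gram determinant.

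\begin{lem}\label{fe}
(1) At a finite place let $\CF$ be a right translate of $\CF_\CL$. Then $Q(\CF,\mu)\phi$ is a Laurent polynomial in $\mu$, and
$$Q(\CF,\mu)=\epsilon\,\mu\big(\mathfrak f(\CL)/\fc(\Pi)\big)\,Q(\CF,\mu^*),$$
where the constant $\epsilon\ne0$ does not depend on the translate.

(2) At a real place let $\CF$ be a right derivative of $\CF_0$, and let $\phi$ be finite under the maximal compact subgroup. Then $Q(\CF,s)\phi$ is a polynomial in $s$, and $Q(\CF,s)=\epsilon\,Q(\CF,-s)$ with $\epsilon$ independent of the derivative.
\end{lem}

\begin{proof}
By Lapid and Rallis \cite{LR}, applying the normalized intertwining operator to $\CF$ multiplies the doubling integral by a constant times $\gamma(1/2,\Pi\times\mu)$. The agreement of their $\gamma$-factor with that of $\Pi$ is in \cite{LR} for real and split places and in \cite{CZ} otherwise.

The normalizing factor is $\prod_{i=0}^{2n-1}\gamma(i+1-2n,\eta^i\mu|_F)$ times an exponential in $\mu$. Up to a constant, the exponential depends on $V$ only through the Gram determinant of the basis of $V^\triangle$ in which the operator is written (see \cite{GI}). So the Gindikin--Karpelevich formula shows that the normalized operator sends $b_{2n}(\mu)\CF_\CL$ to a constant times $\mu(\mathfrak a\det L')\,b_{2n}(\mu^*)\CF_\CL$, with $\mathfrak a$ independent of $V$ and $\CL$. It commutes with right translation.

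This proves the functional equation up to an exponential that is independent of $V$, $\CL$ and $\pi$. Take for $V$ a sum of hyperbolic planes with its standard lattice, and for $\pi$ a spherical representation. Then $\mathfrak f=\fc(\Pi)=\CO$, and $Q$ is a nonzero constant on the spherical vector by Lemma \ref{sph}. Hence the exponential is trivial. The real case is the same, with an orthonormal basis of $V$ in place of a basis of $L'$.

In both cases $Q(\CF,\mu)\phi$ stays in a finite-dimensional space. At a finite place it is a Laurent series with exponents bounded below, convergent for unitary $\mu$. The functional equation bounds the exponents above. At a real place it is holomorphic for $\re s>-1/2$. It has polynomial growth for $\re s\ge0$, by \eqref{cosh} and Stirling's formula. So it is entire of polynomial growth.
\end{proof}

\subsection{Special vectors}
At a finite place unramified in $K$ we put $\Gamma=\Gamma(\Lambda\oplus\fc\CO e)$. At a split place this is the usual newform subgroup of $GL_{2n}(F)$.

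At a real place let $\CK_G=U(V_+)\times U(V_-)$ be the maximal compact subgroup defined by the orthonormal basis $x_i,x_i^*,w,e$. We label the two definite summands so that $e\in V_+$. The stabilizer of $e$ in $\CK_G$ is $\CK$. Hence the $\CK_G$-types with a $\CK$-fixed vector are the spaces of spherical harmonics on $V_+$, and each has a total degree. Write
$$L(s+1/2,\Pi)=\prod_{j=1}^{2n}\Gamma_\BC(s+\beta_j).$$
We put $\ell_0=\sum\beta_j-n$ if $\lambda<0$, and $\ell_0=\sum\beta_j-n-1$ if $\lambda>0$.

\begin{prop}[Newforms]\label{new}
There is a $\CK$-fixed vector $\phi^\circ\in\pi$ such that
\begin{equation}\label{zeta}
E_1(\tau)Z(\phi^\circ,\tau)=\prod_i(1+X_i)^\kappa\cdot L(1/2,\Pi\times\tau).
\end{equation}
The line $\BC\phi^\circ$ has the following description.

{\bf N1.} At a finite place unramified in $K$, we have $\kappa=0$ and $\pi^\Gamma=\BC\phi^\circ$.

{\bf N2.} At a finite place ramified in $K$, the space $\pi^\CK$ is free of rank one over the Hecke algebra of $(H,\CK)$. Its generators are the nonzero multiples of $\phi^\circ$.

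{\bf A.} At a real place, $\pi$ contains no spherical harmonics of degree less than $\ell_0$. The $\CK$-fixed vectors of degree $\ell_0$ are the multiples of $\phi^\circ$.
\end{prop}

We call $\phi^\circ$ the newform of $\pi$. The proposition is proved in the next section.

\section{Rankin--Selberg convolution}

Inside $V^\square$ let $V^+=V\oplus K(0,e)$, and put
$$x_n=(e,e),\qquad x_n^*=\frac{(e,-e)}{2\langle e,e\rangle}.$$
Then $V^+=W\oplus Kx_n\oplus Kx_n^*$. So $G^+=U(V^+)$ is the group $H$ with $r$ replaced by $n$, and it contains $G$. For an $n$-tuple $\tau^+$ we have $\CK^+$, $I(\tau^+)$, $f_{\tau^+}$ and $W_{\tau^+}$ as in Section \ref{s21}.

We fix a section $\CF$ on $U(V^\square)$ and a supply of right translations $Y$.

At a finite place $\CF=\CF_\CL$ with $\CL=\Lambda^\square\oplus\CO x_n\oplus\fd^{-1}x_n^*$, and $Y$ is an element of $G^+$. Here $L'=\Lambda^\vee\oplus\CO e$, so $\mathfrak f(\CL)=\fc(\Pi)\fp^\kappa$ by \eqref{kappa}.

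At a real place let $g_1=m(\mathrm{diag}(1,\dots,1,2^{-1/2}))\in G^+$. Then $g_1\CK^+g_1^{-1}$ contains $\CK_G$ and fixes $\CF_0$. We take $\CF=g_1^{-1}\CF_0$, so $\CF(1)$ is a constant times $2^{-(2n-1)s}$. We let $Y$ run over $\mathcal U(\mathfrak g^+)g_1$, and we use only $\CK_G$-finite vectors $\phi$.

In both cases we define
$$\Psi(\phi,Y;\tau^+)=\frac{E_1(\tau^+)}{L(1/2,\Pi\times\tau^+)}\int_{U_1N\backslash G}B(\pi(g)\phi)\,(YW_{\tau^+})(g)\,dg .$$

\begin{prop}\label{key}
The integral converges when all entries of $\tau^+$ have real part greater than $-1/2$ if $K$ is a field, and when they have large real part if $K$ is split. The function $\Psi$ is holomorphic and symmetric in $\tau^+$. There is a constant $c\ne0$ such that, for $\tau^+=(\mu,\tau)$,
\begin{equation}\label{keyeq}
\Psi(\phi,Y;\tau^+)=c\,\Xi\big(Q(Y\CF,\mu)\phi,\ \tau\big).
\end{equation}
\end{prop}

\begin{proof}
Write $g=m(t)g_0k$ as in \eqref{gauge}. The element $g_0$ lies in the unitary group of $Kx_n+Kw+Kx_n^*$. Its Iwasawa component $t_n$ there satisfies $|t_n|\asymp\|g_0^{-1}x_n\|^{-1}$.

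Suppose $K$ is a field. Then $|t_n|\asymp y$, and the $g_0$ with $y$ of a given order of magnitude have volume $O(y^{-1})$. The standard bound for Whittaker functions on $GL_n$ gives
$$|(YW_{\tau^+})(g)|\ll\delta_N(t)^{1/2}|\det t|^{1/2}\,y\,\|g\|^\varepsilon\max_{\sigma\in S_n}\big|(\sigma\tau^+)(t_1,\dots,t_n)\big| .$$
Combine this with \eqref{gauge}. Up to $\|g\|^{2\varepsilon}$, the integrand with respect to $d^\times t_1\cdots d^\times t_n$ is bounded by $|t_1\cdots t_n|^{1/2}\max_\sigma|\sigma\tau^+|$. It decays rapidly outside the cone $|t_1|\ll\dots\ll|t_n|\ll1$. This gives convergence. If $K$ is split, the Whittaker function vanishes outside such a cone in each component, and the moderate growth of $B$ suffices. The symmetry of $\Psi$ is that of $W_{\tau^+}$.

To prove \eqref{keyeq}, take $\re\tau$ deep in the positive chamber and then $\re\mu$ large. All integrals below then converge absolutely. Put
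$$f(g)=\int_H\CF(hg)f_\tau(h^{-1})\,dh,\qquad g\in G^+ .$$
Consider the stabilizer of $Kx_n$ in $G^+$. Its unipotent radical preserves $V^\triangle$ and is normalized by $H$. Its factor $GL_1$ also preserves $V^\triangle$, and acts on $\CF$ by $\mu|\cdot|^n$. Hence $f$ lies in the principal series induced from $\tau^+$ for the flag $x_n,x_1,\dots,x_r$. It is fixed by $\CK_0^+$, or by $\CK^+$ at a real place. Therefore it is $f(1)$ times the spherical vector.

The restriction of $\CF$ to $U(W^\square)$ is, up to a constant, the section of Lemma \ref{sph} for the character $\mu|\cdot|^{1/2}$. Also $b_{2n-1}(\mu|\cdot|^{1/2})=b_{2n}(\mu)/L(1,\eta\mu|_F)$. So that lemma, applied to $\tau^{-1}$, gives
\begin{equation}\label{f1}
f(1)=c'\,\frac{A_1(\tau^+)E_1(\tau^+)}{A_1(\tau)E_1(\tau)\,b_{2n}(\mu)} .
\end{equation}

Put $\phi'=\int_G(Y\CF)(g)\pi(g)\phi\,dg$. We unfold the integral defining $W_\tau$ and substitute $g\mapsto h^{-1}g$:
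\begin{align*}
\frac{Z(\phi',\tau)}{A_1(\tau)}
&=\int_{U_1N_P\backslash H}\int_G(Y\CF)(g)\,B(\pi(hg)\phi)\,f_\tau(w_0h)\,dg\,dh\\
&=\int_{U_1N_P\backslash G}B(\pi(g)\phi)\,(Yf)(w_0g)\,dg\\
&=\int_{U_1N\backslash G}B(\pi(g)\phi)\int_{N_P\backslash N}(Yf)(w_0ug)\psi_N(u)\,du\,dg .
\end{align*}
For $u\in N$ we have $ux_n-x_n=ue-e$. So $N_P\backslash N$ acts on $x_1,\dots,x_n$ as $N_n$, and $\psi_N$ is its standard character. The function $f(w_0\,\cdot)$ belongs to the opposite flag $x_n,x_r,\dots,x_1$. The inner integral is thus a Jacquet integral, and it equals $f(1)A_1(\tau^+)^{-1}(YW_{\tau^+})(g)$. Now \eqref{f1} gives \eqref{keyeq} in our range. Analytic continuation gives it in general.
\end{proof}

\begin{lem}\label{nonzero}
Let $K$ be a field and let all entries of $\tau^+$ have nonnegative real part. Then some $\Psi(\phi,Y;\tau^+)$ is nonzero, except possibly when the place is finite and ramified in $K$ and some $X_i=-1$. In that case the statement holds if we also allow the functions $\Psi'$ obtained on replacing $f_{\tau^+}$ by the vector $f'_{\tau^+}$ of Appendix \ref{app}.
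\end{lem}

\begin{proof}
By symmetry we may assume that $\re\tau^+$ is dominant. Then $A_1$, $E_1$ and $L(1/2,\Pi\times\tau^+)$ are finite and nonzero. The Jacquet integral for $GL_n$, followed by the integral over $U_1N\backslash G$, is a continuous bilinear form on $\pi\times I(\tau^+)$. By Lemma \ref{cyclic} it is enough to show that this form is not zero.

The $G$-orbit of $Kx_1+\dots+Kx_n$ is open in the isotropic Grassmannian of $V^+$, and its stabilizer is $m(GL_r)U_1N$. Take sections supported in a small neighborhood of this point. We are reduced to finding a function in the Whittaker model of $\tau^+$ on $GL_n$ whose restriction to $GL_r$ pairs nontrivially with $a\mapsto B(\pi(m(a))\phi)$. Choose $\phi$ with $B(\phi)\ne0$. The restrictions in question include all smooth functions of compact support modulo $N_r$ with the right equivariance (see \cite{Ke} for $K=\BC$). So such a function exists.
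\end{proof}

When $K$ is a field we let $\CJ$ be the linear span of the functions $\Psi(\phi,Y;\cdot)$.

\subsection{Non-archimedean case}
Suppose first that $K$ is a field. Let $\mathcal H_j$ be the ring of Laurent polynomials in $X_1,\dots,X_j$ that are invariant under permutations and inversions. By the Satake isomorphism $\mathcal H_r$ and $\mathcal H_n$ are the spherical Hecke algebras of $H$ and $G^+$. Put $p_\pm=\prod_{i=1}^n(1+X_i^{\pm1})$.

\begin{lem}\label{ideal}
We have $\CJ=p_+^\kappa\mathcal H_n$, and $\kappa=0$ if $K/F$ is unramified.
\end{lem}

\begin{proof}
By \eqref{keyeq} and Lemma \ref{fe}, each $\Psi\in\CJ$ is a Laurent polynomial of bounded degree in its first variable $X$, and
$$\Psi(X)=\epsilon X^\kappa\Psi(X^{-1}).$$
By symmetry the same holds in every variable. Moreover $\CJ$ is an $\mathcal H_n$-module, because $W_{\tau^+}$ is a Hecke eigenfunction. Lemma \ref{nonzero} at the point $(1,\dots,1)$ gives $\epsilon=1$.

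If $K/F$ is unramified, the same lemma at a point with $X=-1$ gives $\kappa=0$. Then $\CJ$ is an ideal of $\mathcal H_n$ with no common zero, so it is the whole ring.

If $K/F$ is ramified, let $\CJ'$ be the span of the functions $\Psi'$. Lemma \ref{cyclic} gives $p_-\CJ'\subset\CJ$. It follows that $\Psi'(X)=X^{\kappa+1}\Psi'(X^{-1})$ near the unit circle.

If $\kappa=0$, then $\CJ'$ vanishes wherever some $X_i=-1$. By Lemma \ref{nonzero} the ideal $\CJ$ has no common zero.

If $\kappa=1$, then $\CJ$ vanishes there, so $p_+^{-1}\CJ$ is an ideal of $\mathcal H_n$. This ideal contains $(X_1\cdots X_n)^{-1}\CJ'$. By Lemma \ref{nonzero} it has no common zero.
\end{proof}

Write $p_+^\kappa$ as a combination of functions $\Psi$ and put $\mu=1$ in \eqref{keyeq}. After averaging over $\CK$ and scaling we obtain a vector $\phi^\circ$ satisfying \eqref{zeta}.

To identify it, let $L_j$ be the dual of $\Lambda^\vee\oplus\fp^{-j}e$, for those integers $j$ for which this dual is even. There is $g_j$ in the unitary group of $Kx_n+Kx_n^*$ with $g_j\CL=L_j^\square$ and $g_jx_n\in\varpi^{-j}\CO^\times x_n$. Hence $g_j\CF$ is a constant times $X^{-j}\CF_{L_j^\square}$. Let $e_j$ be the projection onto the $\Gamma(L_j)$-fixed vectors. By \eqref{denom},
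\begin{equation}\label{lead}
Q(g_j\CF,\mu)=Q(g_j\CF,\mu)e_j=c_jX^{-j}\big(e_j+O(X)\big),\qquad c_j\ne0 .
\end{equation}

\begin{proof}[Proof of N2]
The compact groups $\Gamma(L_j)$ decrease, and their intersection lies in $\CK$. So a vector $\phi\in\pi^\CK$ is fixed by some $\Gamma(L_j)$. By \eqref{keyeq} and \eqref{lead}, $\Xi(\phi,\cdot)$ is a coefficient, with respect to $X$, of an element of $\CJ$. By Lemma \ref{ideal} it lies in $\mathcal H_r\cdot\Xi(\phi^\circ,\cdot)$. The map $\Xi$ is $\mathcal H_r$-linear, and it is injective by Lemma \ref{norm}. So $\phi^\circ$ is a basis of $\pi^\CK$. The units of $\mathcal H_r$ are the nonzero constants.
\end{proof}

\begin{proof}[Proof of N1, inert case]
Here $\Gamma=\Gamma(L_0)$, and every $\Gamma(L_j)$ contains $\CK$. The unitary group of a self-dual lattice is transitive on the primitive vectors of a given norm. Hence the $G$-orbit of a self-dual lattice in $V^+$ is determined by its intersection with $K(0,e)$. This gives $G^+=\bigcup_jGg_j\CK^+$.

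For $j<0$ the operator $Q(g_j\CF,\mu)$ vanishes, by \eqref{lead} and its invariance under $X\mapsto X^{-1}$. For $j=0$ it equals $c_0e_0$ for the same reason. Lemma \ref{ideal} now gives a finite sum
$$1=\sum_{j\ge0}\Psi(\phi_j,g_j;\cdot),\qquad\phi_j\in\pi^{\Gamma(L_j)} .$$
Let $j$ be maximal with $\phi_j\ne0$. The coefficient of $X^{-j}$ on the right is a nonzero multiple of $\Xi(\phi_j,\cdot)$, which is not zero. So $j=0$ and $\pi^\Gamma\ne0$.

For any $\phi\in\pi^\Gamma$ the function $\Psi(\phi,g_0;\cdot)$ is independent of $\mu$ and symmetric, hence constant. So $\Xi(\phi,\cdot)$ is constant, and $\phi\in\BC\phi^\circ$ by Lemma \ref{norm}.
\end{proof}

At every finite place, the Casselman--Shalika formula expands $Z(\phi,\tau)$ in Schur functions when $\phi$ is $\CK$-fixed. The coefficient of the trivial one is $B(\phi)$. So \eqref{zeta} implies
\begin{equation}\label{B1}
B(\phi^\circ)=1 .
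\end{equation}

\begin{proof}[Proof of N1, split case]
By \cite{JPS} the space $\pi^\Gamma$ is a line $\BC\phi$. Take $L=\Lambda\oplus\fc\CO e$. Then $\CF_{L^\square}$ is a right translate of $\CF$ by a unipotent element of $G^+$. By \eqref{denom} and Lemma \ref{fe}, $Q(\CF_{L^\square},\mu)\phi$ is a power series that is preserved up to a constant by $\mu\mapsto\mu^*$. So it is a constant nonzero multiple of $\phi$. As above, symmetry shows that $\Xi(\phi,\cdot)$ is constant, and the constant is $B(\phi)$.

The same applies to $\pi\otimes\omega\circ\det$, with its functional $B_\omega$. Write $L(s+1/2,\pi)=\prod_{j=1}^{2n}(1-y_jq^{-s})^{-1}$. Let $z_1,\dots,z_{2n-1}$ be the Satake parameters of $I(\tau)\otimes\omega\circ\det$, with $z_n$ that of $\omega$. We have shown that
$$|E_1(\tau)Z_\omega(\phi,\tau)|^2=\gamma(z_n)\prod_{i=1}^{2n-1}\prod_{j}|1-y_jz_i|^{-2},\qquad
\gamma(z_n)=|B_\omega(\phi)|^2\prod_j|1-y_jz_n|^2 .$$
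By \eqref{relation} the left side is symmetric in all the $z_i$. So $\gamma$ is constant if $n>1$. If $n=1$ it is constant by Hecke's computation in the Kirillov model. Thus
\begin{equation}\label{split}
|E_1(\tau)Z_\omega(\phi,\tau)|^2=|B(\phi)|^2\prod_j|1-y_j|^2\prod_{i,j}|1-y_jz_i|^{-2} .
\end{equation}
Lemma \ref{norm} now shows that $B(\phi)\ne0$. We take $\phi^\circ=\phi/B(\phi)$.
\end{proof}

\subsection{Archimedean case}
By \eqref{keyeq}, Lemma \ref{fe} and symmetry, the elements of $\CJ$ are symmetric polynomials in $s_1,\dots,s_n$. Each sign change multiplies them by $\epsilon$. Lemma \ref{nonzero} at the origin gives $\epsilon=1$. The invariant differential operators act on $W_{\tau^+}$ by all symmetric polynomials in the $s_i^2$. So $\CJ$ is an ideal in this ring. It has no common zero, hence $1\in\CJ$.

The order of a derivative now plays the part of the level $j$. The complement $\mathfrak q$ of the noncompact part of $\mathfrak g$ in that of $\mathfrak g^+$ consists of the operators that exchange the line $\BC(0,e)$ with a line of $V_+$. As a real $\CK_G$-module it is $V_+$. Apply the Poincar\'e--Birkhoff--Witt theorem and average over $\CK_G$. This shows that $\CJ$ is spanned by the functions
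$$\Psi(\xi)=\sum_i\Psi(\phi_i,Y_ig_1;\cdot),\qquad
\xi=\sum_i\phi_i\otimes Y_i\in\big(\pi\otimes\mathrm{Sym}^\ell\mathfrak q_\BC\big)^{\CK_G},\quad\ell\ge0 .$$
We regard $\xi$ as an equivariant polynomial map $V_+\to\pi$, homogeneous of degree $\ell$. It is determined by $\xi(e)\in\pi^\CK$, which involves harmonics of degree at most $\ell$. Every $\CK$-fixed vector of degree $\ell$ has this form. Put $Q(\xi,s)=\sum_iQ(Y_i\CF_0,s)\phi_i$.

\begin{lem}\label{laplace}
As $s\to+\infty$ we have $Q(\xi,s)=c_\ell\,s^{\ell-\ell_0}\big(\xi(e)+o(1)\big)$ with $c_\ell\ne0$.
\end{lem}

\begin{proof}
The quotient $Y_i\CF_0/\CF_0$ is a polynomial in $s$ of degree at most $\ell$, with bounded coefficients. Its top coefficient at $g$ is a constant times the value of the polynomial $Y_i$ on the logarithmic differential of the height of $g^{-1}V^\triangle$. For $k\in\CK_G$ we have $k^{-1}V^\triangle=\{(k^{-1}x,x)\}$. The differential in the direction $u\in V_+$ is then a nonzero constant times $\re\langle k^{-1}e,u\rangle$. So the top coefficient at $k$ is a nonzero constant times $Y_i(k^{-1}e)$.

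Let $(a,b)$ be the signature of $V$. By \eqref{cosh} and Laplace's method, the integral over $G$ is asymptotic to a nonzero constant times
$$2^{-2ns}s^{\ell-ab}\int_{\CK_G}\pi(k)\xi(k^{-1}e)\,dk=2^{-2ns}s^{\ell-ab}\,\xi(e).$$
The factor $b_{2n}(\mu)/L(1/2,\Pi\times\mu)$ is a constant times
$$2^{2ns}\prod_{j=1}^n\Gamma(s+j)^2\Big/\prod_{j=1}^{2n}\Gamma(s+\beta_j)\ \sim\ 2^{2ns}s^{n^2+n-\sum\beta_j}.$$
Finally $ab=n^2$ if $\lambda<0$, and $ab=n^2-1$ if $\lambda>0$.
\end{proof}

\begin{proof}[Proof of A]
Since $Q(\xi,s)$ is a polynomial, Lemma \ref{laplace} shows that $\xi=0$ for $\ell<\ell_0$. Write $1=\sum_\ell\Psi(\xi_\ell)$, and let $\ell$ be maximal with $\xi_\ell\ne0$. The coefficient of $s^{\ell-\ell_0}$ on the right is a nonzero multiple of $\Xi(\xi_\ell(e),\cdot)$, which is not zero. So $\ell=\ell_0$, and $\pi$ has a nonzero $\CK$-fixed vector of degree $\ell_0$.

For any $\xi$ of degree $\ell_0$ we have $Q(\xi,s)=c_{\ell_0}\xi(e)$. By symmetry $\Xi(\xi(e),\cdot)$ is then constant. Since $\Xi$ is injective, these vectors form a line, and one of them satisfies \eqref{zeta}.
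\end{proof}

This completes the proof of Proposition \ref{new}. Inverting the Whittaker transform in \eqref{zeta}, we find $B(\pi(m(a))\phi^\circ)=\mathcal W(a)$ for $a\in GL_r(\BC)$, where
\begin{equation}\label{std}
\mathcal W(a)=\frac1{r!}\int_{(i\BR)^r}\frac{L(1/2,\Pi\times\tau)}{E_1(\tau)}\,
\frac{\overline{W_\tau(m(a))}}{|A_0(\tau)|^2}\,\prod_{j=1}^r\frac{ds_j}{4\pi i} .
\end{equation}
We call $\mathcal W$ the standard Bessel function. It depends only on the $\beta_j$, and it equals $1$ if $n=1$.

\section{Norms of newforms and main formula}\label{s4}

We first compute the norms of the local newforms. We then compare our local measures with the Tamagawa measure and deduce the central value formula.

\subsection{Local norms}\label{s41}
We attach a number $I_v$ to each place.

If $v$ is real, put
$$I_v=4^{1-n}\,\frac{\prod_{i<j}\Gamma_\BC(\beta_i+\beta_j)}{\Gamma_\BC(\beta_1+\dots+\beta_{2n})} .$$

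If $v$ is split, write $L(s+1/2,\pi_v)=\prod_{j=1}^{2n}(1-y_jq^{-s})^{-1}$ for the standard factor of $\pi_v$ on $GL_{2n}(F_v)$, where some $y_j$ may be zero. Put
$$I_v=\frac{\big(1-\prod_j|y_j|^2\big)\prod_j|1-y_j|^2}{\prod_{i,j}(1-y_i\bar y_j)} .$$

If $v$ is finite and not split, write $L(1/2,\Pi_v\times\mu)=\prod_{j=1}^{2n}(1-y_jX)^{-1}$. Set $y_{2n+1}=-1$ if $v$ is ramified in $K$ and the conductor exponent of $\Pi_v$ is even. Set $y_{2n+1}=0$ otherwise. Let $\sigma_i$ be the elementary symmetric functions of $y_1,\dots,y_{2n+1}$, and put
$$I_v=\frac{1-\sigma_{2n}+\sigma_1\sigma_{2n+1}-\sigma_{2n+1}^2}{\prod_{1\le i<j\le2n+1}(1-y_iy_j)} .$$

\begin{prop}\label{norms}
At every place $(\phi^\circ,\phi^\circ)=I_v/\Delta_v$.
\end{prop}

\begin{proof}
We insert \eqref{zeta} or \eqref{split} into Lemma \ref{norm}. When $K_v$ is a field, the $y_j$ or the $\beta_j$ are permuted by complex conjugation, because $\Pi_v$ is unitary and conjugate self-dual.

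\emph{Non-split case.} At an inert place $(2^rr!)^{-1}|A_0E_0|^{-2}d\tau$ is Weyl's measure on the conjugacy classes of the compact group $USp(2r)$. At a ramified place it is this measure divided by $\prod|1+X_i|^2=\det(1+g)$. That factor cancels when $\kappa=1$. So in all cases
$$\Delta_v(\phi^\circ,\phi^\circ)=\int_{USp(2r)}\prod_{j=1}^{2r+3}\det(1-y_jg)^{-1}dg .$$
This is the multigraded Hilbert series of the invariants of $2r+3$ vectors under the symplectic group. By the fundamental theorems of invariant theory, these invariants form the polynomial ring in the entries of a skew matrix of size $2r+3$, modulo its Pfaffians of size $2r+2$. The entry $(i,j)$ has degree $y_iy_j$. The Buchsbaum--Eisenbud resolution \cite{BE} has generators of degrees $\sigma_{2n+1}/y_i$, then $\sigma_{2n+1}y_i$, then $\sigma_{2n+1}^2$. So the series is $I_v$. The value $y_{2n+1}=-1$ is reached by dominated convergence.

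\emph{Split case.} Here we obtain
$$\Delta_v(\phi^\circ,\phi^\circ)=\prod_j|1-y_j|^2\int_{U(2n-1)}\prod_{j=1}^{2n}|\det(1-y_jg)|^{-2}dg .$$
The invariants of $2n$ vectors and $2n$ covectors under $GL_{2n-1}$ are generated by their pairings. The only relation is that the determinant of the pairings vanishes. This gives $I_v$.

\emph{Real case.} We use Gustafson's integral \cite{Gu}. For $2r+2$ numbers $\beta_j$ of positive real part it states that
$$\int_{(i\BR)^r}\frac{\prod_{l,j}\Gamma(\beta_j\pm s_l)}{\prod_l\Gamma(\pm2s_l)\prod_{l<l'}\Gamma(\pm s_l\pm s_{l'})}\prod_l\frac{ds_l}{2\pi i}
=2^rr!\,\frac{\prod_{j<j'}\Gamma(\beta_j+\beta_{j'})}{\Gamma(\beta)} .$$
Here $\beta=\sum\beta_j$, and a product is taken over all choices of sign. The function $|L(1/2,\Pi\times\tau)|^2$ is $16^{nr}(2\pi)^{-2r\beta}$ times the numerator. By the duplication formula $|A_0E_0|^2$ is $16^{nr/2}$ times the denominator. Our measure $d\tau$ is $2^{-r}$ times the one above. Hence
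$$\Delta_v(\phi^\circ,\phi^\circ)=2^{2nr-r}(2\pi)^{-2r\beta}\,\frac{\prod_{j<j'}\Gamma(\beta_j+\beta_{j'})}{\Gamma(\beta)}=I_v .\qedhere$$
\end{proof}

For $v\notin S$ the formulas reduce to
\begin{equation}\label{unr}
I_v=\frac{L(1,\pi_v,\Ad)}{\zeta_{F_v}(2n)\,L(1/2,\Pi_v)},
\end{equation}
in agreement with Liu's unramified computation \cite[Theorem 2.2]{Li}.

\subsection{Measures}
Let $\nu$ be the number of places of $F$, finite or infinite, that ramify in $K$.

\begin{lem}\label{meas}
The Tamagawa measure on $(U_1N)(\BA_F)$ is $c_Uc_N$ times the product of the local measures of Section \ref{s21}, where
$$c_U=\frac{2^\nu(D_F/D_K)^{1/2}}{L(1,\eta)},\qquad
c_N=\mathbf N(\fc)^{nr}\,D_K^{nr(2n-1)/3}\,(D_K/D_F^2)^{-(n^2-1)/2}\,D_F^{-r/2}.$$
\end{lem}

\begin{proof}
Identify $U_1$ with $K^\times/F^\times$. Its Tamagawa measure is $L(1,\eta)^{-1}$ times the product of the quotients of $\zeta_{K_v}(1)dx/|x|$ by $\zeta_{F_v}(1)dx/|x|$. Here the additive measures are self-dual for the global characters. The product of the volumes of the maximal compact subgroups is $2^\nu(D_F/D_K)^{1/2}$. This gives $c_U$.

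The Tamagawa measure on $N$ is the product of the self-dual measures on the coordinates in the original basis. The entry $(i,j)$ of $N/N_P=N_n$ has been rescaled by $\theta^{i-j}$. So this quotient contributes
$$\prod_{i<j\le n}D_K^{j-i-1/2}=D_K^{nr(n+1)/6-nr/4}.$$

The rescaling acts on $N_P$ through the modulus $|\det|^n$. By \eqref{kappa} and the product formula, $\prod_v|\theta'_v|=\mathbf N(\fc)$. So it contributes $\big(\mathbf N(\fc)^rD_K^{nr/2}\big)^n$.

Before rescaling, $N_P\cap\CK$ has $nr/2$ coordinates running over $\fd$, and $r$ coordinates running over cosets of the trace zero part of $\fd$. Put $d_0=D_K/D_F^2$. Each coordinate of the first kind contributes $D_K^{-1/2}d_0^{-1}$. Each of the second kind contributes $(D_Fd_0)^{-1/2}$, because $\fd$ is locally generated by an element of trace zero. The product of all these factors is $c_N$.
\end{proof}

\subsection{Main formula}
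A \emph{newform} in $\pi$ is a nonzero multiple $\varphi$ of $\otimes_v\phi_v^\circ$. By the uniqueness of Bessel functionals there is a number $\widehat\varphi(1)$ such that
$$P\big(\pi(m(a))\varphi\big)=\widehat\varphi(1)\prod_{v|\infty}\mathcal W_v(a_v),\qquad a\in GL_{n-1}(K\otimes\BR),$$
where $\mathcal W_v$ is the standard Bessel function \eqref{std}. We call $\widehat\varphi(1)$ the first Bessel coefficient of $\varphi$.

\begin{thm}\label{main}
Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ and $\pi$ satisfy the Assumption, and let $\varphi$ be a newform in $\pi$. Then
$$L^S(1/2,\Pi)=C\cdot\frac{L^S(1,\pi,\Ad)}{(\varphi,\varphi)}\cdot|\widehat\varphi(1)|^2,$$
where
$$C=\frac{2^{k-\nu}\,D_K^{\,n^2/2-n(n-1)(2n-1)/3}}{D_F^{\,n(2n-1)/2}\,\mathbf N(\fc)^{n(n-1)}}\cdot
\frac{L(1,\eta)}{\zeta_F^S(2n)\prod_{j=2}^{2n-1}L(j,\eta^j)}\cdot\prod_{v\in S}I_v$$
and the $I_v$ are given in Section \ref{s41}. In particular $L(1/2,\Pi)\ne0$ if and only if $\widehat\varphi(1)\ne0$.
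\end{thm}

\begin{proof}
We apply the Ichino--Ikeda formula for Bessel periods \cite[\S1.3]{BPC} to $\pi$ and the trivial character of $U_1$. The component group has order $2^{k+1}$, and the constant function $1$ on $[U_1]$ has norm square $2$. So for every factorizable $\varphi'\in\pi$,
$$\frac{|P(\varphi')|^2}{(\varphi',\varphi')}=2^{-k}c_Uc_N\,\mathcal M\prod_v\frac{\alpha_v(\varphi'_v,\varphi'_v)}{\mathcal M_v\,(\varphi'_v,\varphi'_v)},\qquad
\mathcal M=\frac{\Delta\,\zeta_F(2n)L(1/2,\Pi)}{L(1,\pi,\Ad)} .$$
Here $\Delta=\prod_v\Delta_v$, and $\mathcal M_v$ is the local factor of $\mathcal M$.

Take $\varphi'=\pi(m(a))\varphi$, with $a$ chosen so that no $\mathcal W_v(a_v)$ vanishes. By \eqref{B1} and Proposition \ref{norms}, the quotient $\alpha_v(\varphi_v',\varphi_v')/(\varphi_v',\varphi_v')$ equals $\Delta_v/I_v$ at a finite place. At a real place it equals $|\mathcal W_v(a_v)|^2\Delta_v/I_v$. By \eqref{unr} the factors outside $S$ are equal to $1$. Cancelling the standard Bessel functions, we get
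$$\frac{|\widehat\varphi(1)|^2}{(\varphi,\varphi)}=2^{-k}c_Uc_N\,\Delta\,\frac{\zeta_F^S(2n)L^S(1/2,\Pi)}{L^S(1,\pi,\Ad)}\prod_{v\in S}I_v^{-1}.$$
Lemma \ref{meas} turns this into the stated formula.
\end{proof}

\appendix
\section{Principal series of odd unitary groups}\label{app}

We collect the facts about $I(\tau^+)$ that were used in Section 3, and we write $\tau$ for $\tau^+$. Let $K$ be a field. At a finite place ramified in $K$ the group $G^+$ has a second special maximal compact subgroup $\CK'$. It is the stabilizer of $\bigoplus_i(\CO x_i\oplus\fp\fd^{-1}x_i^*)\oplus\CO w$. Let $f'_\tau\in I(\tau)$ be the $\CK'$-fixed vector with $f'_\tau(1)=1$.

\begin{lem}\label{cyclic}
(1) At a finite ramified place, the $\CK'$-average of $f_\tau$ is $c\prod_i(1+X_i^{-1})f'_\tau$, with $c>0$ independent of $\tau$.

(2) Suppose $\re s_1\ge\dots\ge\re s_n\ge0$. Then $f_\tau$ generates $I(\tau)$, unless the place is finite and ramified and some $X_i=-1$. In that case $f_\tau$ and $f'_\tau$ together generate $I(\tau)$.
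\end{lem}

\begin{proof}
(1) The set $\CK^+/(\CK^+\cap\CK')$ is the Lagrangian Grassmannian of rank $n$ over the residue field. Its Schubert cells are indexed by the subsets $J\subset\{1,\dots,n\}$, and the cell $J$ has $\prod_{i\in J}q^{n+1-i}$ points. The representatives of the $i$-th sign change in $\CK^+$ and in $\CK'$ differ by $\varpi$ in the $i$-th coordinate of the torus. So $f'_\tau$ equals $\prod_{i\in J}q^{-(n+1-i)}X_i$ on the cell $J$.

The invariant pairing of $f'_\tau$ with $f_{\tau^{-1}}$ is therefore a positive constant times $\prod_i(1+X_i)$. Computing the same pairing over $\CK'$, and replacing $\tau$ by $\tau^{-1}$, gives (1).

(2) At a real place this is Kostant's theorem \cite{Ko}. At a finite place let $\sigma$ be the principal series of the smaller unitary group formed from the unitary entries of $\tau$. By the determination of $R$-groups due to Keys and Goldberg \cite{Go}, $\sigma$ is the sum of $2^d$ inequivalent irreducible representations. Here $d$ is the number of distinct nontrivial $\mu_i$ that are trivial on $F^\times$. An unramified character of this kind exists only when $K/F$ is ramified, and it has $X=-1$. So $\sigma$ is irreducible outside the exceptional case, and it has length two in that case.

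In the exceptional case, permute the entries so that the last one has $X=-1$. The intertwining operator for the last sign change is then an endomorphism of $\sigma$. It multiplies the two spherical vectors by $(1-q^{-1}X)/(1-X)$ and by $X$ times this number. These scalars differ, so the two vectors lie in different summands.

Thus $I(\tau)$ is a standard module containing $f_\tau$, or a sum of two standard modules that contain $f_\tau$ and $f'_\tau$ respectively. The unique maximal submodule of a standard module is the kernel of the long intertwining operator. The Gindikin--Karpelevich factors do not vanish at arguments of positive real part. So the spherical vectors are not in these kernels, and they generate.
\end{proof}

\end{document}
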